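\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathsf D}
\newcommand{\jp}{\langle p\rangle}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{The Semi-Classical Limit from the Einstein--Dirac Equations\\ to the Einstein--Vlasov System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
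We derive the massive Einstein--Vlasov system from the Einstein--Dirac equations in the limit $\hbar\to0$, with no symmetry, smallness or regularization. For well-prepared mixed states on a closed three-manifold, the quantum solution exists on any compact time interval of the classical one. The metric, the energy-momentum tensor and the density operator converge at rate $\hbar$. As a consequence, every smooth globally hyperbolic Einstein--Vlasov spacetime with locally bounded momenta is, on each compact set, a $C^2$ limit of Einstein--Dirac spacetimes. We build on the Lagrange multiplier formulation of the matrix Wigner equation, which Golse, Leopold, Mauser, M\"oller and Saffirio introduced for external electromagnetic fields. A perturbation of the metric exerts a force of order $1/\hbar$ on the state. We show that this is a constraint force, and subtract its multiplier to obtain a stability estimate that is uniform in $\hbar$.
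\end{abstract}

\section{Introduction}

Fermions of spin $\frac12$ that interact through gravity are described, in the mean-field approximation, by a Lorentzian metric $g$ and a family of spinors $\psi_j$ solving the Einstein--Dirac system
\begin{equation}\label{ED}
\e\gamma^A\nabla_A\psi_j=\psi_j,\qquad \Ein(g)+\Lambda g=T^\e:=(2\pi\e)^3\sum_jT[\psi_j].
\end{equation}
Here $\e$ is the scaled Planck constant, the particle mass is $1$, and $\Lambda\in\mathbb R$. The factor $(2\pi\e)^3$ is the volume of a phase space cell, so that about $\e^{-3}$ fermions produce a field of order one. The classical model of the same gas is the Einstein--Vlasov system. This paper is about the passage from the first model to the second as $\e\to0$.

For Newtonian gravity this is the limit from Hartree to Vlasov--Poisson, which is well understood \cite{LP,BPSS,LS,CLS}. For the Dirac equation in an external electromagnetic field, the limit was obtained with Wigner matrices in \cite{GMMP,Sp}. It was extended to rough time-dependent potentials in \cite{GLMMS}; see \cite{GM} for convergence rates. Limits with a self-consistent Maxwell field are treated in \cite{LeS,Sa,BP}. On a fixed curved spacetime, WKB analysis of the Dirac equation leads to geodesic motion \cite{Au,OK}.

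Much less is known when the metric is an unknown. Static spherically symmetric solutions of \eqref{ED} were computed in \cite{FSY}. Andr\'easson and Blomqvist \cite{AB} observed numerically that they resemble Einstein--Vlasov steady states as the number of fermions grows. Huneau and Luk list the semi-classical limit of the Einstein equations with a Klein--Gordon field as an open problem \cite[Problem 8.15]{HL}. We know of no earlier proof of the limit for the evolution problem \eqref{ED}, even for short times or with symmetry.

There are three obstacles. The metric enters the Dirac operator at leading order and in a non-scalar way, so that the usual estimates degenerate as $\e\to0$. The system appears to lose a derivative even for fixed $\e$ \cite{FR,Ch,LMZ}. Finally, the initial data must solve the Einstein constraints exactly. We overcome all three, and our result can be summarized as follows.

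\begin{theorem*}
Smooth solutions of the Einstein--Vlasov system are limits of exact solutions of \eqref{ED} on arbitrarily large compact regions. For well-prepared mixed states the error is $O(\e)$, and the limit is stable under perturbations of the quantum data of size $c\,\e^{3/2}$.
\end{theorem*}

\subsection{The Einstein--Vlasov system}

Let $\Sigma$ be a closed, connected, oriented three-manifold. It is parallelizable. We fix an oriented frame $Z_1,Z_2,Z_3$, let $dx$ be the density giving it unit volume, and put $Z_0=\partial_t$. We consider Lorentzian metrics on $[0,t_*]\times\Sigma$ with spacelike slices, with lapse $N>0$, shift $X$ and induced metric $q$. We identify $g$ with the matrix $g(Z_\mu,Z_\nu)$.

Let $e_0=N^{-1}(\partial_t-X)$, and let $e_1,e_2,e_3$ be obtained from $Z_1,Z_2,Z_3$ by Gram--Schmidt. Capital indices refer to this frame and are raised with $\operatorname{diag}(-1,1,1,1)$. For $\xi\in T_x^*\Sigma$ set
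\[
p_a=\xi(e_a),\qquad p^0=\jp=\sqrt{1+|p|^2},\qquad \lambda_\pm=\pm N\jp-\xi(X).
\]
With $\{F,G\}=\partial_\xi F\cdot\partial_xG-\partial_xF\cdot\partial_\xi G$, the Einstein--Vlasov system for $g$ and $f(t,x,\xi)\ge0$ is
\begin{equation}\label{EV}
\partial_tf+\{\lambda_+,f\}=0,\qquad \Ein(g)+\Lambda g=T[f],\qquad T[f]^{AB}=\int f\,p^Ap^B\,\frac{d^3p}{p^0}.
\end{equation}

\subsection{The Einstein--Dirac--von Neumann system}

In the frame $(e_A)$, spinors are $\mathbb C^4$-valued functions. Let $\alpha^1,\alpha^2,\alpha^3$ and $\beta=\operatorname{diag}(I_2,-I_2)$ be the Dirac matrices. Put $\alpha^0=I_4$ and $\gamma^A=i\beta\alpha^A$, so that $\gamma^A\gamma^B+\gamma^B\gamma^A=2g^{AB}$. We write $\nabla$ for the spin connection, and
\[
\D=\gamma^A\nabla_A,\qquad T[\psi]^{AB}=\e\,\Im\big(\psi^*\alpha^{(A}\nabla^{B)}\psi\big).
\]
For $u=(\det q)^{1/4}\psi$, the Dirac equation reads $i\e\partial_tu=H(g)u$, where
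\begin{equation}\label{H}
H(g)=-i\e A^j(g)Z_j+N\beta+\e M(g,\partial g),\qquad A^j=N\alpha^ae_a^j-X^j .
\end{equation}
Here $M$ is a smooth matrix function, and $\partial g$ stands for all the $Z_\mu g$. Coefficient functions such as $M$ may always depend smoothly on $(t,x)$ as well. Since the current $\psi^*\alpha^A\psi$ is conserved, $H(g)$ is symmetric on $\mathfrak H=L^2(\Sigma,dx;\mathbb C^4)$. The density operator
\[
R=(2\pi\e)^3\sum_j|u_j\rangle\langle u_j|
\]
solves $i\e\partial_tR=[H(g),R]$ and determines $T^\e$. We thus regard \eqref{ED} as a system for $(g,R)$.

The Weyl symbol of $H(g)$ is $P+\e P_1$, where
\[
P=N(\alpha\cdot p+\beta)-\xi(X)=\lambda_+\Pi_++\lambda_-\Pi_-,\qquad \Pi_\pm=\frac12\Big(I_4\pm\frac{\alpha\cdot p+\beta}{\jp}\Big).
\]

\subsection{The Lagrange multiplier}\label{sec:mult}

Let $\Op$ be the quantization of Appendix \ref{app:calc}. If $R\approx(2\pi\e)^3\Op(W)$, we call $W$ the Wigner matrix of $R$. Following \cite{GLMMS}, we write its limiting equation as
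\begin{equation}\label{Liou}
\partial_tW+\tfrac12\big(\{P,W\}-\{W,P\}\big)+i[P_1,W]=-i[P,Y],\qquad [P,W]=0,
\end{equation}
where $Y$ is the Lagrange multiplier of the constraint $[P,W]=0$. Call a matrix $B$ \emph{off-diagonal} if $\Pi_+B\Pi_+=\Pi_-B\Pi_-=0$. As observed in \cite{GLMMS}, every such matrix can be absorbed by a multiplier, because
\begin{equation}\label{inv}
[P,[P,B]]=4N^2\jp^2B .
\end{equation}

We apply this idea to the \emph{linearization in the metric}. Changing $g$ by $h$ changes $P$ by some $\delta P$, and adds the force $\e^{-1}[\delta P,W]$ to the Wigner equation. The eigenvalues of $P$ have constant multiplicity, so for any derivative $\delta$,
\begin{equation}\label{scalar}
\Pi_\pm(\delta P)\Pi_\pm=(\delta\lambda_\pm)\Pi_\pm .
\end{equation}
Hence the force is off-diagonal. By \eqref{inv} it has a multiplier that involves $h$ but no derivative of $h$. Once this multiplier is subtracted from the state, the remaining force is of the size of $\partial h$. This is exactly what the energy estimate for the Einstein equations controls.

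\section{Main results}

A \emph{data set} for \eqref{ED} is a triple $(q,k,S)$ of a smooth metric on $\Sigma$, a smooth second fundamental form, and a finite-rank operator on $\mathfrak H$ with smooth kernel. It is required to satisfy the Einstein constraints with $R(0)=(2\pi\e)^3SS^*$. Solutions are taken in the wave gauge of Section \ref{sec:prelim}. The norms $\|\cdot\|_s$ are defined in Section \ref{sec:not}.

\begin{theorem}\label{thm1}
Let $(\bar g,f)$ be a smooth solution of \eqref{EV} on $[0,t_*]\times\Sigma$ with $f\not\equiv0$. Assume that $f(0)=\tr(a^{\rm in}a^{{\rm in}*})$, where $a^{\rm in}=\Pi_+a^{\rm in}\Pi_+\in C_c^\infty(T^*\Sigma,\mathbb M_4(\mathbb C))$. Let $W$ be the solution of \eqref{Liou} for the metric $\bar g$ with $W(0)=a^{\rm in}a^{{\rm in}*}$. Then $\tr W=f$, and for each $r\in\mathbb N$ there are $\e_0,c,C>0$ such that the following holds for $0<\e<\e_0$.

\smallskip
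\noindent{\rm(a)} There is a data set $(q^\e,k^\e,S^\e)$ that launches a smooth solution $(g^\e,R^\e)$ of \eqref{ED} on all of $[0,t_*]\times\Sigma$. It satisfies $\operatorname{rank}R^\e\le C\e^{-3}$, $0\le R^\e\le C\e^3$, and
\[
\|g^\e-\bar g\|_{C^2_tH^r_x}+\|T^\e-T[f]\|_{C_tH^r_x}+\sup_t\big\|R^\e-(2\pi\e)^3\Op(W)\big\|_{\mathfrak S^1}\le C\e .
\]

\noindent{\rm(b)} Let $(q,k,S)$ be any data set with
\[
\|q-q^\e\|_3+\|Z(q-q^\e)\|_3+\|k-k^\e\|_3+\|S-S^\e\|_4\le c\,\e^{3/2}.
\]
Then it launches a smooth solution $(g,R)$ on $[0,t_*]\times\Sigma$. With $T$ its energy-momentum tensor, we have for all $t$
\[
\|g-\bar g\|_{L^2}+\|\partial(g-\bar g)\|_{L^2}+\|T-T[f]\|_{L^2}+\big\|R-(2\pi\e)^3\Op(W)\big\|_{\mathfrak S^1}\le C\e .
\]
\end{theorem}

If $\sqrt{f(0)}$ is smooth one can take $a^{\rm in}=\sqrt{f(0)/2}\,\Pi_+$, and other choices describe polarized spin. The second theorem drops this assumption and the compactness of $\Sigma$, at the price of the rate.

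\begin{theorem}\label{thm2}
Let $(\mathcal M,\bar g,f)$ be a smooth, connected, orientable, globally hyperbolic solution of the Einstein--Vlasov system. Assume that the momenta in the support of $f$ are bounded over compact subsets of $\mathcal M$. Then each compact set $\mathcal K\subset\mathcal M$ has a neighbourhood carrying, for all small $\e$, smooth solutions of \eqref{ED} with finitely many spinors, such that $g^\e\to\bar g$ in $C^2$ and $T^\e\to T[f]$ uniformly.
\end{theorem}

\begin{remark}
The bound $R^\e\le C\e^3$ is the scaling of the Pauli principle. It implies the condition $\|R^\e\|_{\mathfrak S^2}^2\le C\e^3$ of \cite{GLMMS} and excludes pure states. Our data are also well prepared: they lie in the positive energy band and are adapted to the metric. We prove nothing about a single spinor, about ill-prepared data, or about the Dirac sea, and we do not treat the scalar field of \cite{HL}.
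\end{remark}

\begin{remark}
Besides the multiplier, we borrow from \cite{GLMMS} the use of $L^2$ bounds for mixed states and the direct estimate of remainders with rough coefficients. Square roots of density operators were used for Vlasov--Poisson in \cite{CLS}, and commutator estimates against a regular solution in \cite{BPSS,LS}. The expansion in Proposition \ref{prop:app} is a coupled version of adiabatic perturbation theory \cite{PST}. Justifying a high-order expansion by a stability estimate is a standard method of nonlinear geometric optics \cite{Gu}. Taking $\nabla\psi$ as an unknown to avoid the loss of derivatives appears in \cite{FR,ZW}.
\end{remark}

\subsection{Notation}\label{sec:not}

The Schatten classes are denoted by $\mathfrak S^p$. The letter $Z$ stands for any of $Z_1,Z_2,Z_3$, and $Z^I$ for a product of $|I|$ of them. For a function on $\Sigma$ with values in a Hilbert space we put
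\[
\|v\|_s=\sum_{|I|\le s}\|(\e Z)^Iv\|_{L^2},\qquad \|v\|_\infty=\sup_x|v(x)|.
\]
An operator $B$ is regarded as the function $x\mapsto B(x,\cdot)$, with $|B(x)|^2=(2\pi\e)^3\int|B(x,y)|^2dy$. Thus $\|B\|_0=(2\pi\e)^{3/2}\|B\|_{\mathfrak S^2}$, and only $x$-derivatives are counted in $\|B\|_s$.

The Sobolev and Moser inequalities \cite[Ch.~13]{Ta} give, for $s\ge2$, $|I|+|J|\le s$ and uniformly in $\e\le1$,
\begin{equation}\label{moser}
\|v\|_\infty\le C\e^{-3/2}\|v\|_2,\qquad
\|(\e Z)^Iv\,(\e Z)^Jw\|_0\le C\big(\|v\|_\infty\|w\|_s+\|v\|_s\|w\|_\infty\big).
\end{equation}
They also give $\|F(v_0+v)-F(v_0)\|_s\le C\|v\|_s$ for smooth $F$, when $v_0$ is bounded in $C^s$ and $v_0+\theta v$, $0\le\theta\le1$, stays in a compact subset of the domain of $F$.

A family of functions is \emph{regular} if it has an asymptotic expansion in $C^\infty$ in nonnegative powers of $\e$. Unless a norm is named, $O(\e^n)$ refers to all derivatives. The class $\A$ consists of the pseudodifferential operators with regular, compactly supported symbols; see Appendix \ref{app:calc}. Constants never depend on $\e$.

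\section{Proof of the main theorems}

\subsection{Outline of the proof}

In Section \ref{sec:prelim} we reduce \eqref{ED} to a hyperbolic system without loss of derivatives, study the linearized constraints, and prove three kernel estimates. In Section \ref{sec:p1} we construct approximate solutions of any order, prove that they are stable uniformly in $\e$, and correct their data so that the constraints hold exactly. This gives Theorem \ref{thm1}. Theorem \ref{thm2} follows in Section \ref{sec:p2} by localization and approximation.

\subsection{Preliminaries}\label{sec:prelim}

Define the gauge vector and the reduced Ricci tensor by
\[
V^\lambda=g^{\mu\nu}\big(\Gamma(g)-\Gamma(\bar g)\big)^\lambda_{\mu\nu},\qquad \Ric^{\rm red}_{AB}=\Ric_{AB}-\nabla_{(A}V_{B)} .
\]
Then $\Ric^{\rm red}$ equals $-\frac12g^{\mu\nu}Z_\mu Z_\nu g$ plus a smooth function of $(g,\partial g)$. We use the reduced system
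\begin{equation}\label{red}
\Ric^{\rm red}=T^\e-\tfrac12(\tr_gT^\e)g+\Lambda g,\qquad \e\gamma^A\big(\nabla_A+\tfrac14V_A\big)\psi_j=\psi_j .
\end{equation}
The gauge term in the Dirac equation is chosen to make the following identity exact.

\begin{lemma}\label{lem:id}
Let $g$ be any smooth metric, let $\psi$ solve the second equation in \eqref{red}, and put $\chi_A=\e(\nabla_A-\frac14V_A)\psi$. Then
\begin{equation}\label{chi}
\e\gamma^B\big(\nabla_B+\tfrac14V_B\big)\chi_A-\chi_A=\tfrac12\e^2\Ric^{\rm red}_{AB}\gamma^B\psi .
\end{equation}
Moreover $T[\psi]^{AB}=\Im(\psi^*\alpha^{(A}\chi^{B)})$, and $\dv T[\psi]$ is linear in $(V,\nabla V)$ with smooth coefficients.
\end{lemma}

The proof is in Appendix \ref{app:spin}. In terms of $u$, the modified Dirac equation is $i\e\partial_tu=H'(g)u$, with $H'=H-\frac{i\e}4N\alpha^AV_A$. We use it to eliminate $\partial_tu$ from $\chi_0$, and write
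\[
(\det q)^{1/4}(\psi,\chi_0,\dots,\chi_3)=\mathcal C(g)u,\qquad \mathcal C(g)=c^j(g)\,\e Z_j+c^0(g)+\e c'(g,\partial g).
\]

Our unknown will be a square root $S(t)$ of the state, with $R=(2\pi\e)^3SS^*$. Put $U=\mathcal C(g)S$ and $\varrho(U)(x)=(2\pi\e)^3(UU^*)(x,x)$. We consider the system
\begin{align}
g^{\mu\nu}Z_\mu Z_\nu g&=F(g,\partial g)+G(g)\varrho(U),\label{wave}\\
i\e\partial_tS&=H'(g)S-SH(g),\label{S}
\end{align}
in which \eqref{wave} is the first equation of \eqref{red}. The term $SH(g)$ cancels from $SS^*$ and from $\varrho(U)$. Its purpose is to remove the fast phases from $S$.

The equation for $\psi$ and \eqref{chi}, with $\Ric^{\rm red}$ replaced by the right side of \eqref{red}, together take the form
\begin{equation}\label{U}
i\e\partial_tU=\mathbf H(g)U-UH(g)+\e^2\mathbf K(g,\varrho(U))U .
\end{equation}
Here $\mathbf K$ is a smooth matrix function, and
\[
\mathbf H(g)=\big(-i\e A^j(g)Z_j+N\beta\big)\otimes I_5+\e\mathbf M(g,\partial g).
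\]

Given $(q,k)$, we prescribe $(g,\partial_tg)|_{t=0}=\mathfrak g(q,k)$ in the usual way. The lapse and shift are those of $\bar g$, $k$ determines $\partial_tq$, and $V|_{t=0}=0$ determines $\partial_tN$ and $\partial_tX$. Then $\mathfrak g$ is a smooth function of $(q,Zq,k)$, its first component is affine in $q$, and it maps the data $(\bar q,\bar k)$ of $\bar g$ to $(\bar g,\partial_t\bar g)|_{t=0}$. The constraints read $\Phi_\e=0$, where
\[
\Phi_\e(q,k,S)=\Big(\tfrac12\big(\operatorname{Scal}_q+(\tr k)^2-|k|^2\big)-\Lambda,\ \dv k-d\tr k\Big)-T^\e(e_0,\cdot)
\]
and $T^\e$ is computed from $\mathcal C S$ with these values of $(g,\partial g)$.

\begin{lemma}\label{lem:loc}
Fix $\e$ and smooth data $(g,\partial_tg,S)|_{t=0}$ with $S(0)$ of finite rank. Then \eqref{wave}--\eqref{S} has a smooth local solution, which satisfies \eqref{U}. It extends as long as $g$ takes values in a compact set of metrics with spacelike slices and $\|g\|_3+\|\partial g\|_3+\|U\|_3$ stays bounded. If the data come from a data set $(q,k,S)$, then $V=0$ and $(g,R)$ solves \eqref{ED}.
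\end{lemma}

\begin{proof}
Write $S(0)=\sum_j|u_j\rangle\langle v_j|$ with finitely many smooth orthonormal $v_j$. Regard the $\chi_{j,A}$ as independent unknowns, with data given by $\mathcal C u_j$. Then \eqref{red} and \eqref{chi}, with $\Ric^{\rm red}$ replaced as above, form a quasilinear symmetric hyperbolic system for $(g,\partial g,\psi_j,\chi_j)$. It has a smooth local solution, which extends while it stays in a compact subset of the state space and is bounded in $C^1$ \cite[Ch.~16]{Ta}. Recall that $H^3\subset C^1$.

By Lemma \ref{lem:id}, $\chi_{j,A}$ and $\e(\nabla_A-\frac14V_A)\psi_j$ solve the same linear equation with the same data. They therefore agree. Let $v_j(t)$ solve $i\e\partial_tv_j=H(g)v_j$. These functions remain orthonormal, and $S=\sum_j|u_j(t)\rangle\langle v_j(t)|$ has the stated properties.

Finally, \eqref{red} gives
\[
\Ein+\Lambda g-T^\e=\nabla_{(A}V_{B)}-\tfrac12(\dv V)g_{AB}.
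\]
For a data set, $V=0$ at $t=0$, and the constraints then give $\nabla V=0$ there. Taking the divergence and using Lemma \ref{lem:id}, we obtain a linear homogeneous wave equation for $V$. Hence $V=0$.
\end{proof}

We turn to the constraints. Let $L(\delta q,\delta k)$ be the linearization at $(\bar q,\bar k)$ of the geometric part of $\Phi_\e$, plus an \emph{arbitrary} term of order zero in $\delta q$ with smooth coefficients. Put $\mathcal O=\{f(0)>0\}\subset T^*\Sigma$ and
\[
\mathfrak m(\delta f)=\int\delta f\,(\jp,-\xi)\,d^3p .
\]
For a vector field $\zeta$, let $\mathbb L\zeta$ be the trace-free part of the Lie derivative of $\bar q$ along $\zeta$. The next lemma says that the matter removes the obstruction to linearization stability found in \cite{Mo}.

\begin{lemma}\label{lem:con}
There is a finite-dimensional space $\mathcal F$ of smooth triples $(\delta q,\delta k,\delta f)$, with $\delta f\in C_c^\infty(\mathcal O)$, such that
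\[
\big(w,\zeta,(\delta q,\delta k,\delta f)\big)\longmapsto L(w\bar q+\delta q,\ \mathbb L\zeta+\delta k)-\mathfrak m(\delta f)
\]
maps $H^{m+2}\times H^{m+2}\times\mathcal F$ onto $H^m$ for every $m\ge0$. Smooth right sides have smooth preimages.
\end{lemma}

\begin{proof}
The operator $(w,\zeta)\mapsto L(w\bar q,\mathbb L\zeta)$ has principal part $(-\Delta w,\dv\mathbb L\zeta)$, so it is elliptic. Its cokernel is a finite-dimensional space of smooth pairs $(\omega,\eta)$, where $\omega$ is a function and $\eta$ is a vector field. It suffices to show that such a pair vanishes if it annihilates $L(\delta q,\delta k)-\mathfrak m(\delta f)$ for all smooth triples.

Varying $\delta f$ gives $\omega\jp=\xi(\eta)$ on $\mathcal O$. The functions $\jp,p_1,p_2,p_3$ are linearly independent on every open set of momenta. Hence $(\omega,\eta)=0$ on a nonempty open subset of $\Sigma$.

Varying $\delta k$ gives $\nabla_{(i}\eta_{j)}=-\omega\bar k_{ij}$. Differentiating this and commuting derivatives expresses $\nabla^2\eta$ linearly in $(\omega,\nabla\omega,\eta)$. Varying $\delta q$ expresses $\nabla^2\omega-(\Delta\omega)\bar q$, and hence $\nabla^2\omega$, linearly in $(\omega,\eta,\nabla\eta)$. So $(\omega,\nabla\omega,\eta,\nabla\eta)$ solves a linear homogeneous ODE along every curve. As $\Sigma$ is connected, it vanishes identically.
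\end{proof}

The last preliminary lemma deals with rough coefficients.

\begin{lemma}\label{lem:ker}
Let $B\in\A$ and let $\varphi$ be a scalar function, acting by multiplication. Then
\[
\|\varphi B\|_s\le C\|\varphi\|_s,\qquad \|B\varphi\|_s\le C\|\varphi\|_0,\qquad \|[\varphi,B]\|_s\le C\e\|Z\varphi\|_s .
\]
The first two bounds also hold for matrix-valued $\varphi$.
\end{lemma}

\begin{proof}
By \eqref{decay}, the integral of $\e^3|(\e Z_x)^IB(x,y)|^2$ in either variable is bounded uniformly in the other. This gives the first two bounds.

The kernel of $[\varphi,B]$ is $(\varphi(x)-\varphi(y))B(x,y)$. Terms in which a derivative $\e Z_x$ falls on $\varphi$ are covered by the first bound. For the others, let $d$ be a Riemannian distance and use
\[
\iint_{d(x,y)\le\rho}|\varphi(x)-\varphi(y)|^2\,dx\,dy\le C\rho^5\|Z\varphi\|_0^2 .
\]
This follows from the translation estimate in charts for small $\rho$, and from Poincar\'e's inequality otherwise. A dyadic decomposition and \eqref{decay} then bound the squared norm by
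\[
C\e^{-3}\sum_{l\ge0}2^{-6l}(2^l\e)^5\|Z\varphi\|_0^2\le C\e^2\|Z\varphi\|_0^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}\label{sec:p1}

\begin{proposition}\label{prop:app}
For each $n\ge1$ there are regular families $\tilde g$ and $(\tilde q,\tilde k)$, with leading terms $\bar g$ and $(\bar q,\bar k)$, and there is $\tilde S\in\A$, such that:
\begin{enumerate}
\item[\rm(i)] $\mathcal E:=\partial_t\tilde S+\frac i\e\big(H'(\tilde g)\tilde S-\tilde SH(\tilde g)\big)\in\e^n\A$;
\item[\rm(ii)] $\tilde g$ and $\tilde U=\mathcal C(\tilde g)\tilde S$ satisfy \eqref{wave} up to $O(\e^n)$;
\item[\rm(iii)] $(\tilde g,\partial_t\tilde g)|_{t=0}=\mathfrak g(\tilde q,\tilde k)+O(\e^n)$, with equality in the first component, and $\Phi_\e(\tilde q,\tilde k,\tilde S(0))=O(\e^n)$.
\end{enumerate}
The principal symbol $a$ of $\tilde S$ satisfies $a=\Pi_+a\Pi_+$, $a(0)=a^{\rm in}$, $aa^*=W$ and $\tr W=f$. The energy-momentum tensor of $(\tilde g,\tilde S)$ is $T[f]+O(\e)$.
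\end{proposition}

\begin{proof}
\underline{Step 1: the residual.} The Foldy--Wouthuysen matrix
\[
\Omega(g)=\frac{\jp+(\alpha\cdot p+\beta)\beta}{\sqrt{2\jp(\jp+1)}}
\]
is unitary, and $\Omega^*P\Omega=N\jp\beta-\xi(X)$. We look for $\tilde S=\Op(\Omega b\,\Omega^*)$, with $\Omega=\Omega(\tilde g)$ and $b$ regular and compactly supported. By \eqref{moyal},
\begin{equation}\label{res}
\mathcal E=\Op\Big(\Omega\Big(\frac i\e N\jp[\beta,b]+\mathcal D_{\tilde g}b\Big)\Omega^*\Big)+\e\mathcal R,\qquad\mathcal R\in\A .
\end{equation}
Here, with $a=\Omega b\,\Omega^*$ and $P+\e P_1'$ the symbol of $H'$,
\begin{equation}\label{Dg}
\Omega(\mathcal D_gb)\Omega^*=\partial_ta+\tfrac12\big(\{P,a\}-\{a,P\}\big)+i(P_1'a-aP_1).
\end{equation}
If $(\tilde g,b)$ changes by $O(\e^n)$, then $\mathcal R$ changes by an element of $\e^n\A$.

The coefficients of $\mathcal D_g$ depend only on $(g,\partial g)$. If $b=\operatorname{diag}(b_+,b_-)$ commutes with $\beta$, then by \eqref{scalar} the diagonal blocks of $\mathcal D_gb$ are
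\begin{equation}\label{transport}
\partial_tb_\pm+\{\lambda_\pm,b_\pm\}+(\text{terms of order zero in }b).
\end{equation}
The same computation shows that the diagonal blocks of \eqref{Liou} form a linear transport system. So $W$ is uniquely determined by $W(0)$.

\smallskip
\underline{Step 2: the case $n=1$.} Take $\tilde g=\bar g$ and $(\tilde q,\tilde k)=(\bar q,\bar k)$, so that $V=0$ and $H'=H$. Let $b_0=\operatorname{diag}(b_+,0)$, where $b_+$ makes the upper block \eqref{transport} vanish and $a=\Omega b_0\Omega^*$ has initial value $a^{\rm in}$. The flow of $\lambda_+$ exists on $[0,t_*]$, so $b_0$ has compact support.

The lower diagonal block of $\mathcal D_{\bar g}b_0$ vanishes too. Indeed, $a=\Pi_+a\Pi_+$ gives $\Pi_-(\partial a)\Pi_-=0$ and, for any derivatives $\partial,\partial'$,
\[
\Pi_-(\partial P)(\partial'a)\Pi_-=(\lambda_+-\lambda_-)\,\Pi_-(\partial\Pi_+)\,a\,(\partial'\Pi_+)\Pi_-=\Pi_-(\partial a)(\partial'P)\Pi_- .
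\]
So the two brackets in \eqref{Dg} cancel in that block. There is therefore a multiplier $y_1$, anticommuting with $\beta$, with $iN\jp[\beta,y_1]=-\mathcal D_{\bar g}b_0$. For $b=b_0+\e y_1$ we obtain (i).

It follows that
\[
\partial_t(\tilde S\tilde S^*)+\tfrac i\e[H,\tilde S\tilde S^*]=\mathcal E\tilde S^*+\tilde S\mathcal E^*\in\e\A .
\]
Write $\tilde S\tilde S^*=\Op(aa^*+\e Y)$ modulo $\e^2\A$. Then \eqref{moyal} shows that $aa^*$ solves \eqref{Liou}, so $aa^*=W$. By \eqref{scalar}, the trace of \eqref{Liou} is
\[
0=\partial_t\tr W+\partial_x\cdot\tr(\partial_\xi P\,W)-\partial_\xi\cdot\tr(\partial_xP\,W)=\partial_t\tr W+\{\lambda_+,\tr W\}.
\]
Hence $\tr W=f$.

The principal symbol of $\tilde U$ is
\begin{equation}\label{sigma}
\sigma=(a,\ ip_0a,\ \dots,\ ip_3a),\qquad p_0=-\jp .
\end{equation}
Since $\Pi_+\alpha^A\Pi_+=(p^A/p^0)\Pi_+$, the energy-momentum tensor is
\begin{equation}\label{Tlead}
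\int\tr\big(\alpha^{(A}W\big)p^{B)}\,d^3p+O(\e)=T[f]^{AB}+O(\e).
\end{equation}
As $(\bar g,f)$ solves \eqref{EV}, we obtain (ii) and (iii).

\smallskip
\underline{Step 3: from $n$ to $n+1$.} We add
\[
\e^nh\ \text{ to }\tilde g,\qquad \e^nb'+\e^{n+1}y\ \text{ to }b,\qquad \e^n(\delta q,\delta k)\ \text{ to }(\tilde q,\tilde k),
\]
where $b'$ commutes and $y$ anticommutes with $\beta$. In \eqref{res}, both $[\beta,b]$ and the expression conjugated by $\Omega$ are $O(\e)$. So the change of the outer factors $\Omega$ and all terms quadratic in the increments are $O(\e^{n+1})$. The terms of order $\e^n$ in (i) and (ii) therefore vanish if
\begin{align}
\mathcal D_{\bar g}b'+\ell_1(h,\partial h)+iN\jp[\beta,y]&=s_1,\label{lin1}\\
\bar g^{\mu\nu}Z_\mu Z_\nu h+\ell_2(h,\partial h)+\int\ell_3(b')\,d\xi&=s_2 .\label{lin2}
\end{align}
Here $s_1,s_2$ are known smooth functions, and the $\ell_i$ are pointwise real-linear maps with smooth coefficients. Moreover $s_1,\ell_1,\ell_3$ have compact support in $\xi$.

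We first choose the data. Take $b'(0)=\frac{\delta f}{2f(0)}b_0(0)$ with $\delta f\in C_c^\infty(\mathcal O)$. Take $(h,\partial_th)|_{t=0}$ so that the first part of (iii) holds to order $n+1$. Then $h(0)$ is a pointwise linear function of $\delta q$. By \eqref{Tlead}, the coefficient of $\e^n$ in $\Phi_\e$ changes by $L(\delta q,\delta k)-\mathfrak m(\delta f)$, for a suitable zeroth-order term in $L$. By Lemma \ref{lem:con} we can make this coefficient vanish.

The diagonal blocks of \eqref{lin1} do not contain $y$. By \eqref{transport}, they form with \eqref{lin2} a linear system of transport and wave equations for $(b',h)$. The transport equations keep $b'$ supported in a fixed compact set. They bound $\|b'(t)\|_{H^m}$ by the data and the time integral of $\|(h,\partial h)\|_{H^m}$. The wave energy estimate gives the converse bound. Picard iteration thus converges on $[0,t_*]$ in every $H^m$, and yields a smooth solution. The off-diagonal blocks of \eqref{lin1} are then solved by the multiplier $y$.
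\end{proof}

We now come to the main estimate.

\begin{proposition}\label{prop:stab}
Let $s\ge3$, $n\ge2$, and let $(\tilde g,\tilde S)$ be as in Proposition \ref{prop:app}. For a solution given by Lemma \ref{lem:loc}, put $h=g-\tilde g$ and
\[
E(t)=\|h\|_s+\|\partial h\|_s+\|U-\tilde U\|_s .
\]
There are $c,C>0$ such that, if $\e$ is small and $E(0)\le c\,\e^{3/2}$, the solution exists on $[0,t_*]$ and $E(t)\le C(E(0)+\e^n)$.
\end{proposition}

\begin{proof}
We work on an interval on which $E\le\e^{3/2}$. By \eqref{moser} and Agmon's inequality,
\begin{equation}\label{boot}
\|\partial h\|_\infty+\|U-\tilde U\|_\infty\le C,\qquad \|h\|_\infty\le C\|h\|_{H^1}^{1/2}\|h\|_{H^2}^{1/2}\le C\e^{-1/2}E\le C\e .
\end{equation}
All $(\e Z)^I\tilde U$ are bounded in $\|\cdot\|_\infty$ by \eqref{decay}. Hence
\begin{equation}\label{rho}
\|\varrho(U)-\varrho(\tilde U)\|_s\le CE .
\end{equation}
A smooth function $\phi$ of $(g,\partial g)$ is the sum of a regular function and a function of norm $\|\cdot\|_s\le CE\le C\e^{3/2}$. So \eqref{moser} gives, for any $v$,
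\begin{equation}\label{mult}
\|(\e Z)^J\phi\,(\e Z)^{J'}v\|_0\le C\|v\|_s\qquad(|J|+|J'|\le s).
\end{equation}
We write $B\simeq B'$ if $\|B-B'\|_s\le C(E+\e^n)$, and we set
\[
\mathcal L_gB=\partial_tB+\tfrac i\e\big(\mathbf H(g)B-BH(g)\big).
\]

\underline{Step 1: linear estimates.} For every $B$ with smooth kernel,
\begin{equation}\label{linest}
\|B(t)\|_s\le C\|B(0)\|_s+C\int_0^t\|\mathcal L_gB\|_s\,dt' .
\end{equation}
Indeed, right multiplication by $H(g)$ is symmetric for the Hilbert--Schmidt product and commutes with $(\e Z_x)^I$. The operator $\e^{-1}(\mathbf H-\mathbf H^*)$ is bounded on $L^2$ by \eqref{boot}. For $|I|\le s$, the commutator $\e^{-1}[(\e Z)^I,\mathbf H(g)]B$ is a sum of terms of the form \eqref{mult}. Gronwall's lemma gives \eqref{linest}.

Next, subtract the wave equations for $g$ and $\tilde g$. By \eqref{rho} we get $\|g^{\mu\nu}Z_\mu Z_\nu h\|_s\le C(E+\e^n)$. Divide by $g^{00}$ and apply $(\e Z)^I$. Since the coefficient of $\partial_t^2$ is now constant, the commutators are of the form \eqref{mult} with $v=\partial h$. The energy estimate for the uniformly Lipschitz metric $g$ gives
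\begin{equation}\label{west}
\|h(t)\|_s+\|\partial h(t)\|_s\le CE(0)+C\int_0^t(E+\e^n)\,dt' .
\end{equation}

\underline{Step 2: the equation for $\tilde U$.} For any smooth metric, Lemma \ref{lem:id} gives the operator identity
\[
\big(i\e\partial_t-\mathbf H-\e^2\mathbf K^{\rm red}\big)\mathcal C=\mathcal C\,(i\e\partial_t-H'),
\]
where $\mathbf K^{\rm red}$ is $\mathbf K$ with $\Ric^{\rm red}$ restored. To see this, note that the difference of the two sides contains no time derivative and annihilates every solution of $i\e\partial_tu=H'u$. By Proposition \ref{prop:app}(i) and (ii), we deduce
\[
\mathcal L_{\tilde g}\tilde U+i\e\mathbf K(\tilde g,\varrho(\tilde U))\tilde U\in\e^n\A .
\]
Comparing with \eqref{U} and using \eqref{rho}, we find
\begin{equation}\label{st2}
\mathcal L_gU\simeq\mathcal L_{\tilde g}\tilde U .
\end{equation}

\underline{Step 3: the singular force.} Let $\kappa$ index the components of $g$; repeated indices are summed. Let $Q_\kappa$ be the derivative of $-i\e A^j(g)Z_j+N\beta$ with respect to $g_\kappa$ at $\tilde g$. On the left it acts on each of the five entries of $\tilde U$. By Taylor's formula, each of $\mathbf H(g)-\mathbf H(\tilde g)$ and $H(g)-H(\tilde g)$ has the form
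\[
h_\kappa Q_\kappa+\e\,(r^j\e Z_j+r^0),\qquad \|r^j\|_s+\|r^0\|_s\le C\e^{-1}\|h\|_\infty\|h\|_s+CE\le CE .
\]
By Lemma \ref{lem:ker}, the terms with $r$ contribute $O(E)$ to $(\mathcal L_g-\mathcal L_{\tilde g})\tilde U$. On the right, we use here that $\tilde Ur^j\e Z_j=(\tilde U\e Z_j)r^j-\tilde U(\e Z_jr^j)$. The same lemma shows that
\[
\tilde Uh_\kappa Q_\kappa-h_\kappa\tilde UQ_\kappa=[\tilde UQ_\kappa,h_\kappa]+\tilde U[h_\kappa,Q_\kappa]
\]
has norm at most $C\e E$, since $[h_\kappa,Q_\kappa]$ is multiplication by a linear function of $\e Zh$.

Put $P_\kappa=\partial P/\partial g_\kappa$. From now on all symbols are evaluated at $\bar g$, and commutators act on each entry of \eqref{sigma}. We have $Q_\kappa\tilde U-\tilde UQ_\kappa\in\Op([P_\kappa,\sigma])+\e\A$, and therefore
\begin{equation}\label{st3}
(\mathcal L_g-\mathcal L_{\tilde g})\tilde U\simeq\tfrac i\e\,h_\kappa\Op([P_\kappa,\sigma]).
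\end{equation}

\underline{Step 4: the multiplier.} Each entry of $\sigma$ is a scalar multiple of $a=\Pi_+a\Pi_+$. By \eqref{scalar}, $[P_\kappa,\sigma]$ is off-diagonal. By \eqref{inv}, the compactly supported symbol
\[
Y_\kappa=-\frac{[P,[P_\kappa,\sigma]]}{4N^2\jp^2}\qquad\text{satisfies}\qquad[P,Y_\kappa]=-[P_\kappa,\sigma].
\]
Set $\mathcal Y=h_\kappa\Op(Y_\kappa)$. By Lemma \ref{lem:ker}, $\|\mathcal Y\|_s\le C\|h\|_s$. In $\mathcal L_{\tilde g}\mathcal Y$, the terms with $\partial_th$ and with $\e^{-1}[\mathbf H(\tilde g),h_\kappa]$ are $O(\|\partial h\|_s)$. Hence
\begin{equation}\label{st4}
\mathcal L_{\tilde g}\mathcal Y\simeq h_\kappa\mathcal L_{\tilde g}\Op(Y_\kappa)\simeq\tfrac i\e\,h_\kappa\Op([P,Y_\kappa])=-\tfrac i\e\,h_\kappa\Op([P_\kappa,\sigma]).
\end{equation}

We claim that $\mathcal L_g\mathcal Y\simeq\mathcal L_{\tilde g}\mathcal Y$. Write each of the two operator differences in Step 3 as $\varphi^j\e Z_j+\varphi^0$. By \eqref{boot}, the coefficients satisfy
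\[
\|\varphi\|_s\le CE,\qquad \|\varphi\|_\infty+\|\e Z\varphi^j\|_\infty\le C\e .
\]
By Lemma \ref{lem:ker} and \eqref{moser}, the contribution of the left action is at most
\[
C\e^{-1}\big(\|\varphi h\|_s+\|\varphi\,\e Zh\|_s\big)\le CE .
\]
Up to a factor $-i$, the contribution of the right action is
\[
\e^{-1}h_\kappa\Big((\Op(Y_\kappa)\e Z_j)\varphi^j+\Op(Y_\kappa)(\varphi^0-\e Z_j\varphi^j)\Big).
\]
The factors on the right depend only on $y$ and are uniformly $O(\e)$. So this term is also $O(E)$, which proves the claim.

\smallskip
\underline{Step 5: conclusion.} Let $B=U-\tilde U-\mathcal Y$. Then
\[
\mathcal L_gB=(\mathcal L_gU-\mathcal L_{\tilde g}\tilde U)-(\mathcal L_g-\mathcal L_{\tilde g})\tilde U-\mathcal L_g\mathcal Y\simeq0,
\]
by \eqref{st2} and because the singular terms \eqref{st3} and \eqref{st4} cancel. The quantity $\|h\|_s+\|\partial h\|_s+\|B\|_s$ is equivalent to $E$. So \eqref{linest}, \eqref{west} and Gronwall's lemma give $E(t)\le C_1(E(0)+\e^n)$. For $c=1/(4C_1)$ and small $\e$, this is at most $\frac12\e^{3/2}$. A continuity argument and Lemma \ref{lem:loc} complete the proof.
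\end{proof}

It remains to solve the constraints exactly.

\begin{lemma}\label{lem:data}
Let $m\ge2$. For small $\e$ there is a data set $(q^\e,k^\e,S^\e)$ with $\operatorname{rank}S^\e\le C\e^{-3}$, with $S^\e$ uniformly bounded in operator norm, and with
\[
\|q^\e-\tilde q\|_{H^{m+2}}+\|k^\e-\tilde k\|_{H^{m+1}}+\|S^\e-\tilde S(0)\|_{m+1}\le C\e^n .
\]
\end{lemma}

\begin{proof}
Let $\Theta_\e$ be the finite-rank projection of Appendix \ref{app:calc}. For $\phi=(\delta q,\delta k,\delta f)\in\mathcal F$ put
\[
S_\phi=\Big(\tilde S(0)+\Op\Big(\frac{\delta f}{2f(0)}a^{\rm in}\Big)\Big)\Theta_\e,\qquad
\Xi_\e(w,\zeta,\phi)=\Phi_\e\big(\tilde q+w\bar q+\delta q,\ \tilde k+\mathbb L\zeta+\delta k,\ S_\phi\big).
\]
The projection changes the kernel by $O(\e^\infty)$.

The matter term in $\Phi_\e$ is a smooth function of $(q,\e Zq,\e k,\e)$ and of the diagonal values of $(2\pi\e)^3(\e Z)^IS_\phi((\e Z)^JS_\phi)^*$, with $|I|,|J|\le1$. These values are polynomials in $\phi$ with regular coefficients. So $\Xi_\e$ is a $C^2$ map, uniformly in $\e$, from a neighbourhood of $0$ in $H^{m+2}\times H^{m+2}\times\mathcal F$ to $H^m$.

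We have $\Xi_\e(0)=O(\e^n)$. Up to $O(\e)$, the derivative $D\Xi_\e(0)$ is the surjective operator of Lemma \ref{lem:con}. Its zeroth-order term is the derivative of the matter term in $q$ at fixed $a^{\rm in}$, and $\mathcal F$ is chosen for this term. Composing with a fixed right inverse and applying the contraction principle, we find a zero of $\Xi_\e$ of size $O(\e^n)$. The pair $(w,\zeta)$ solves a quasilinear elliptic system with smooth coefficients, so it is smooth. The bounds on $S^\e=S_\phi$ follow from Appendix \ref{app:calc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We may assume $r\ge2$. Take $s=r+1$ and $n=m=s+1$. The data of Lemma \ref{lem:data} satisfy $E(0)\le C\e^n$. By Proposition \ref{prop:stab} and Lemma \ref{lem:loc}, they launch a solution of \eqref{ED} on $[0,t_*]$ with $E\le C\e^n$.

Since $\|v\|_{H^s}\le C\e^{-s}\|v\|_s$, the functions $h$, $\partial h$ and $\varrho(U)-\varrho(\tilde U)$ are $O(\e)$ in $H^{r+1}$. By \eqref{wave}, $\partial_t^2h=O(\e)$ in $H^r$. With Proposition \ref{prop:app}, this gives the bounds on $g^\e$ and $T^\e$. Next,
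\[
(2\pi\e)^3\|SS^*-\tilde S\tilde S^*\|_{\mathfrak S^1}\le\|S-\tilde S\|_0\big(\|S\|_0+\|\tilde S\|_0\big)\le CE,
\]
and $\tilde S\tilde S^*-\Op(W)\in\e\A$ has trace norm $O(\e^{-2})$. This gives the trace norm bound. The rank and the eigenvalues of $R^\e$ are constant in time, since the evolution is unitary. Part (a) follows.

For (b), the hypothesis and \eqref{moser} give $E(0)\le Cc\,\e^{3/2}+C\e^n$ with $s=3$. For small $c$, Proposition \ref{prop:stab} applies and gives $E\le\e^{3/2}$ on $[0,t_*]$. We conclude as before.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}\label{sec:p2}

\underline{Step 1: reduction to a closed manifold.} By \cite{BS}, $\mathcal M=\mathbb R\times\Sigma_0$ with spacelike Cauchy slices. After a translation in $t$, choose compact sets $\mathcal K\subset\mathcal K_1\subset\mathcal K_2\subset\mathcal K_3\subset\{0<t<t_*\}$, each in the interior of the next. Let $J^-$ denote the causal past within $\{t\ge0\}$. Then $J^-(\mathcal K_3)$ is compact and is a neighbourhood of $J^-(\mathcal K_2)$.

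If $\Sigma_0$ is closed, take $\Sigma=\Sigma_0$. Otherwise let $\Sigma$ be the double of a connected compact smooth domain whose interior contains the projection of $J^-(\mathcal K_3)$. Extend the lapse, the shift, the spatial metric and $f(0)$ from a neighbourhood of that projection by cutoffs. Let $f$ solve the Vlasov equation for the extended metric.

The new pair, still called $(\bar g,f)$, agrees with the old one on $J^-(\mathcal K_3)$. Its \emph{defect}
\[
\mathsf E=\Ein(\bar g)+\Lambda\bar g-T[f]
\]
is a smooth tensor that vanishes near $J^-(\mathcal K_2)$. If $f\equiv0$ we take $g^\e=\bar g$ and no spinors, so assume $f\not\equiv0$.

\smallskip
\underline{Step 2: equations with a defect.} Add the fixed tensor $\mathsf E$ to the energy-momentum tensor, both in the reduced equations and in the constraints. This changes only the functions $F$ and $\mathbf K$ and the zeroth-order term of $L$. So Propositions \ref{prop:app} and \ref{prop:stab} and Lemma \ref{lem:data} remain valid with the same proofs. The one difference is that the wave equation for $V$ in Lemma \ref{lem:loc} acquires a source proportional to $\dv_g\mathsf E$.

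Suppose that $\mathsf E$ vanishes near $J^-_{\bar g}(\mathcal K')$, with $\mathcal K'$ compact. If $g$ is uniformly close to $\bar g$, then $\mathsf E$ also vanishes near $J^-_g(\mathcal K')$, because limits of causal curves are causal. By the domain of dependence property, $V=0$ on $J^-_g(\mathcal K')$, and the true field equations hold there. The same reasoning applies to Vlasov matter, for which $\dv T[f]=0$.

In particular, if $\sqrt{f(0)}$ is smooth and the defect vanishes near $J^-(\mathcal K_1)$, we obtain solutions of \eqref{ED} on $\mathcal K_1$ that converge as claimed.

\smallskip
\underline{Step 3: general $f$.} Choose a real $\vartheta\in C_c^\infty(T^*\Sigma)$ equal to $1$ on the support of $f(0)$. For small $\tau>0$ and small $(\delta q,\delta k,\delta f)\in\mathcal F$, put
\[
f^{\rm in}_\tau=\vartheta^2\,\big(f(0)+\tau\big)\Big(1+\frac{\delta f}{f(0)}\Big).
\]
This function is the square of a smooth function. At $\tau=0$ it equals $f(0)+\delta f$. By Lemma \ref{lem:con} and the argument of Lemma \ref{lem:data}, there are smooth solutions $(q_\tau,k_\tau,f_\tau^{\rm in})$ of the constraints with source $\mathsf E$. They converge to $(\bar q,\bar k,f(0))$ as $\tau\to0$, in a Sobolev norm of any prescribed order.

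We now use Cauchy stability for the reduced Einstein--Vlasov system \cite{CB,Ri}. For large $m$, suppose that smooth data $(g,\partial_tg,f)$ converge in $H^{m+1}\times H^m\times H^m$ to those of a smooth solution on $[0,t_*]$, with the supports of $f$ in a fixed compact set. Then their solutions eventually exist on $[0,t_*]$, are smooth, and converge in the same norms. This is the $H^m$ energy estimate for the difference, and a fixed smooth source does not affect it.

We thus obtain pairs $(g_\tau,f_\tau)$ with $g_\tau\to\bar g$ in $C^2$ and $T[f_\tau]\to T[f]$ uniformly. By Step 2, the defect of $(g_\tau,f_\tau)$ vanishes on $J^-_{g_\tau}(\mathcal K_2)$, which is a neighbourhood of $J^-_{g_\tau}(\mathcal K_1)$. Apply Step 2 again, with $(g_\tau,f_\tau)$ in place of $(\bar g,f)$. For each $\tau$, this gives solutions of \eqref{ED} on $\mathcal K_1$ whose metrics and energy-momentum tensors converge to $g_\tau$ and $T[f_\tau]$. Letting $\tau=\tau(\e)\to0$ slowly enough proves the theorem.\qed

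\appendix

\section{Explicit calculations}\label{app:spin}

We prove Lemma \ref{lem:id}. We use the Ricci and Lichnerowicz identities
\[
\gamma^B(\nabla_B\nabla_A-\nabla_A\nabla_B)\psi=\tfrac12\Ric_{AB}\gamma^B\psi,\qquad \D^2=\nabla^A\nabla_A-\tfrac14\operatorname{Scal}.
\]
Put $\D'=\D+\frac14V_B\gamma^B-\e^{-1}$, so that $\D'\psi=0$. Then
\[
\D'\nabla_A\psi=\big(\tfrac12\Ric_{AB}-\tfrac14\nabla_AV_B\big)\gamma^B\psi,\qquad \D'(V_A\psi)=(\nabla_BV_A)\gamma^B\psi .
\]
Subtracting one quarter of the second identity from the first, and multiplying by $\e^2$, gives \eqref{chi}. The formula for $T[\psi]$ holds because $\psi^*\alpha^A\psi$ is real.

The Hermitian form $(\psi,\psi')=\psi^*\beta\psi'$ is parallel, and each $\gamma^A$ is skew for it. In particular $\Re(\psi',\gamma^A\psi')=0$ for every $\psi'$. We have $T[\psi]_{AB}=-\e\Re(\psi,\gamma_{(A}\nabla_{B)}\psi)$. Write $\D\psi=\e^{-1}\psi+\phi$, where $\phi=-\frac14V_B\gamma^B\psi$. The two identities above give
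\begin{align*}
\nabla^A\Re(\psi,\gamma_A\nabla_B\psi)&=\Re\big((\psi,\nabla_B\D\psi)-(\D\psi,\nabla_B\psi)\big)=\Re\big((\psi,\nabla_B\phi)-(\phi,\nabla_B\psi)\big),\\
\nabla^A\Re(\psi,\gamma_B\nabla_A\psi)&=\Re(\psi,\gamma_B\D^2\psi)=\Re\big(\psi,\gamma_B(\D+\e^{-1})\phi\big).
\end{align*}
Both right sides are linear in $(V,\nabla V)$.\qed

\section{Wigner matrices and quantization on $\Sigma$}\label{app:calc}

We recall the standard facts that we use; see \cite[Chapters 4, 9 and 14]{Zw}. Functions are identified with half-densities by means of $dx$. Choose cutoffs $\chi_l$ supported in charts, with $\sum\chi_l^2=1$, and set
\[
\Op(b)=\sum_l\chi_l\Op_l^w(b)\chi_l ,
\]
where $\Op_l^w$ is the semi-classical Weyl quantization in the $l$-th chart.

A family of matrix-valued operators, depending smoothly on $t$, belongs to $\A$ if two conditions hold. Its kernel is $O(\e^\infty)$ away from the diagonal. In each chart it is, up to $O(\e^\infty)$, the Weyl quantization of a regular symbol supported in a bounded set of $\xi$.

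\begin{enumerate}
\item The class $\A$ is stable under products, adjoints and $\partial_t$. It is also stable under composition, on either side, with differential operators in $\e Z$ that have regular coefficients. Each $B\in\A$ lies in $\Op(b)+\e\A$ for a unique $\e$-independent symbol $b$, its principal symbol.

\item Weyl symbols on half-densities are invariant modulo $O(\e^2)$, and
\begin{equation}\label{moyal}
\Op(b)\Op(b')\in\Op\big(bb'+\tfrac\e{2i}\{b,b'\}\big)+\e^2\A .
\end{equation}
This also holds when one factor is a differential operator as above, with its Weyl symbol. The remainder is bilinear in the two factors.

\item For $B\in\A$ and all $I$ and $m$,
\begin{equation}\label{decay}
|(\e Z_x)^IB(x,y)|\le C\e^{-3}\big(1+d(x,y)/\e\big)^{-m}.
\end{equation}
The operator norm of $B$ is $O(1)$ and its trace norm is $O(\e^{-3})$. The function $(2\pi\e)^3B(x,x)$ is regular, with leading term $\int b\,d\xi$. Here $d\xi=(\det q)^{1/2}d^3p$.

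\item Let $\Theta_\e=\mathbf 1_{[0,\mu]}(-\e^2\Delta)$, where $\Delta$ is the Laplacian of the metric for which $Z_1,Z_2,Z_3$ are orthonormal. By Weyl's law, its rank is $O(\e^{-3})$. Given finitely many $B\in\A$, the kernels of $B(1-\Theta_\e)$ are $O(\e^\infty)$ if the constant $\mu$ is large enough.
\end{enumerate}

\begin{thebibliography}{99}\small
\bibitem{AB} H. Andr\'easson, J. Blomqvist, The transition to phenomenological behaviour of static solutions of the Einstein--Dirac system for an increasing number of fermions, arXiv:2503.15995.
\bibitem{Au} J. Audretsch, Trajectories and spin motion of massive spin-1/2 particles in gravitational fields, J. Phys. A 14 (1981).
\bibitem{BP} I. Ben Porat, From the Maxwell--Schr\"odinger equation to the Euler--Maxwell equation in the semiclassical limit, arXiv:2610.11199.
\bibitem{BPSS} N. Benedikter, M. Porta, C. Saffirio, B. Schlein, From the Hartree dynamics to the Vlasov equation, Arch. Ration. Mech. Anal. 221 (2016).
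\bibitem{BS} A. Bernal, M. S\'anchez, Smoothness of time functions and the metric splitting of globally hyperbolic spacetimes, Comm. Math. Phys. 257 (2005).
\bibitem{Ch} X. Chen, Global stability of Minkowski spacetime for a spin-1/2 field, arXiv:2201.08280.
\bibitem{CLS} J. Chong, L. Lafleche, C. Saffirio, On the $L^2$ rate of convergence in the limit from the Hartree to the Vlasov--Poisson equation, J. \'Ec. polytech. Math. 10 (2023).
\bibitem{CB} Y. Choquet-Bruhat, Probl\`eme de Cauchy pour le syst\`eme int\'egro-diff\'erentiel d'Einstein--Liouville, Ann. Inst. Fourier 21 (1971).
\bibitem{FSY} F. Finster, J. Smoller, S.-T. Yau, Particlelike solutions of the Einstein--Dirac equations, Phys. Rev. D 59 (1999).
\bibitem{FR} H. Friedrich, A. Rendall, The Cauchy problem for the Einstein equations, arXiv:gr-qc/0002074.
\bibitem{GMMP} P. G\'erard, P. Markowich, N. Mauser, F. Poupaud, Homogenization limits and Wigner transforms, Comm. Pure Appl. Math. 50 (1997).
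\bibitem{GLMMS} F. Golse, N. Leopold, N. Mauser, J. M\"oller, C. Saffirio, The semi-classical limit from the Dirac equation with time-dependent external electromagnetic field to relativistic Vlasov equations, arXiv:2512.17849.
\bibitem{GM} F. Golse, J. M\"oller, The Dirac equation in the classical limit: a duality approach to a convergence rate, arXiv:2610.34086.
\bibitem{Gu} O. Gu\`es, D\'eveloppement asymptotique de solutions exactes de syst\`emes hyperboliques quasilin\'eaires, Asymptotic Anal. 6 (1993).
\bibitem{HL} C. Huneau, J. Luk, High-frequency solutions to the Einstein equations, arXiv:2404.07659.
\bibitem{LS} L. Lafleche, C. Saffirio, Strong semiclassical limits from Hartree and Hartree--Fock to Vlasov--Poisson equations, Anal. PDE 16 (2023).
\bibitem{LMZ} P. LeFloch, Y. Ma, W. Zhang, The global nonlinear stability of Minkowski spacetime with self-gravitating massive Dirac fields, arXiv:2510.20626.
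\bibitem{LeS} N. Leopold, C. Saffirio, Derivation of the Vlasov--Maxwell system from the Maxwell--Schr\"odinger equations with extended charges, arXiv:2308.16074.
\bibitem{LP} P.-L. Lions, T. Paul, Sur les mesures de Wigner, Rev. Mat. Iberoamericana 9 (1993).
\bibitem{Mo} V. Moncrief, Spacetime symmetries and linearization stability of the Einstein equations I, J. Math. Phys. 16 (1975).
\bibitem{OK} M. Oancea, A. Kumar, Semiclassical analysis of Dirac fields on curved spacetime, arXiv:2212.04414.
\bibitem{PST} G. Panati, H. Spohn, S. Teufel, Space-adiabatic perturbation theory, Adv. Theor. Math. Phys. 7 (2003).
\bibitem{Ri} H. Ringstr\"om, \emph{On the Topology and Future Stability of the Universe}, Oxford University Press, 2013.
\bibitem{Sa} T. Salvi, Semi-classical limit of the massive Klein--Gordon--Maxwell system toward the relativistic Euler--Maxwell system via an adapted modulated energy method, arXiv:2502.06622.
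\bibitem{Sp} H. Spohn, Semiclassical limit of the Dirac equation and spin precession, Ann. Physics 282 (2000).
\bibitem{Ta} M. Taylor, \emph{Partial Differential Equations III}, 2nd ed., Springer, 2011.
\bibitem{ZW} P. Zhao, X. Wu, On the local existence for the characteristic initial value problem for the Einstein--Dirac system, arXiv:2509.04167.
\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.
\end{thebibliography}
\end{document}
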